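\documentclass[12pt]{amsart}
\usepackage{amssymb,fullpage}
\numberwithin{equation}{section}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lm}[thm]{Lemma}
\newtheorem{cl}[thm]{Corollary}
\newtheorem{prop}[thm]{Proposition}
\newtheorem*{qtn}{Problems}
\theoremstyle{definition}
\newtheorem{df}{Definition}
\newtheorem{ex}[thm]{Example}

\newcommand{\q}{\mathfrak q}
\newcommand{\g}{\mathfrak g}
\newcommand{\ah}{\mathfrak a}
\newcommand{\be}{\mathfrak b}
\newcommand{\ce}{\mathfrak c}
\newcommand{\n}{\mathfrak n}
\newcommand{\es}{\mathfrak s}
\newcommand{\te}{\mathfrak t}
\newcommand{\ka}{\mathfrak k}
\newcommand{\cs}{\mathcal S}
\newcommand{\cu}{\mathcal U}
\newcommand{\cp}{\mathcal P}
\newcommand{\cd}{\mathcal D}
\newcommand{\co}{\mathcal O}
\newcommand{\cb}{\mathcal B}
\newcommand{\bbk}{\Bbbk}
\DeclareMathOperator{\ind}{ind}
\DeclareMathOperator{\ad}{ad}
\DeclareMathOperator{\trdeg}{trdeg}
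\DeclareMathOperator{\Frac}{Frac}
\DeclareMathOperator{\Der}{Der}
\DeclareMathOperator{\Br}{Br}
\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\tr}{tr}
\renewcommand{\le}{\leqslant}
\renewcommand{\ge}{\geqslant}

\begin{document}

\title[On the weak Gelfand--Kirillov conjecture]
{On maximal commutative subfields of enveloping fields and the weak Gelfand--Kirillov conjecture}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
The weak Gelfand--Kirillov conjecture says that the enveloping field of an algebraic Lie algebra $\q$ becomes a Weyl field after a finite extension of its centre. We prove that, after such an extension, it always becomes the skew field of differential operators on a maximal commutative subfield. The same subfield describes the Poisson field of $\q$. We deduce that the conjecture holds stably for $\q$ if and only if the generic coadjoint orbit is stably rational. This is the case for all $\mathbb Z_2$-contractions. In general the conjecture is false, even stably: we give a counterexample of dimension $44$, which has a polynomial Poisson centre and a commutative polarisation.
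\end{abstract}
\maketitle

\section*{Introduction}

\noindent
The ground field $\bbk$ is algebraically closed and of characteristic zero, and $\q$ is the Lie algebra of a connected affine algebraic group $Q$. The number $b(\q)=(\dim\q+\ind\q)/2$ bounds the transcendence degree of Poisson-commutative subalgebras of the symmetric algebra $\cs(\q)$, and of commutative subalgebras of the enveloping algebra $\cu(\q)$. The bound is attained in $\cs(\q)$ by a theorem of Sadetov~\cite{sad}, and in $\cu(\q)$ by a theorem of Yakimova~\cite{yak}. In~\cite{py}, Panyushev and Yakimova construct polynomial maximal commutative subalgebras for many $\mathbb Z_2$-contractions of semisimple Lie algebras. They close with questions on quantisation and polynomiality, and ask for structure results on such subalgebras for more general Lie algebras.

Polynomiality can fail for elementary reasons (Example~\ref{ex:nonpol}), so we pass to the fields of fractions $\cp(\q)=\Frac\cs(\q)$ and $\cd(\q)=\Frac\cu(\q)$. The best that can happen is that there is a maximal commutative subfield which is purely transcendental over the centre and whose generators have conjugate momenta. Then $\cd(\q)$ is a \emph{Weyl field}, the skew field of fractions of a Weyl algebra. Gelfand and Kirillov~\cite{gk66} conjectured that $\cd(\q)$ is always a Weyl field over a purely transcendental extension of $\bbk$. The Poisson analogue goes back to Vergne~\cite{ver}. The conjecture is true for $\mathfrak{sl}_n$~\cite{gk66} and for solvable algebraic Lie algebras~\cite{bgr,jos,mcc}. It was disproved by Alev, Ooms and Van den Bergh~\cite{aov} for certain semi-direct products, and by Premet~\cite{pre} for the simple Lie algebras outside types $\mathbf A$, $\mathbf C$ and $\mathbf G_2$.

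These counterexamples depend on the centre not being algebraically closed. Gelfand and Kirillov~\cite{gk69} proved that, for semisimple $\q$, the field $\cd(\q)$ becomes a Weyl field after a finite extension of its centre. The examples of~\cite{aov} behave in the same way. The \emph{weak Gelfand--Kirillov conjecture} is the assertion that this happens for every algebraic Lie algebra. As far as we know, it has remained undecided.

We disprove it and describe what is true instead. There are three results.
\begin{itemize}
\item After a finite extension of centres, $\cd(\q)$ is the skew field of differential operators on a variety $Y$, and $\cp(\q)$ is the field of rational functions on $T^*Y$, for one and the same $Y$ (Theorem~\ref{thm:structure}). The function field of $Y$ is a maximal commutative subfield of both, of transcendence degree $b(\q)$.
\item The weak conjecture holds stably for $\q$, that is, after adding Weyl variables, if and only if the generic coadjoint orbit is stably rational (Theorem~\ref{thm:criterion}).
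\item There is a semi-direct product of dimension $44$ whose generic coadjoint orbit is not stably rational (Theorem~\ref{thm:counter}). The weak conjecture and its Poisson analogue both fail for it.
\end{itemize}

Several ingredients come from earlier work. Reduction along abelian and Heisenberg ideals is classical, see~\cite{dix,ngh}; it also underlies~\cite{sad,yak}. Our treatment of the semisimple part is a relative version of~\cite{gk69}. Reduction of enveloping fields modulo $p$ is the method of~\cite{pre}. Tikaradze~\cite{tik} applied it to differential operators and obtained stable rationality in large positive characteristic. We return to characteristic zero by means of a degree bound, as Tsuchimoto~\cite{tsu} and Belov-Kanel and Kontsevich~\cite{bk} did for endomorphisms of Weyl algebras. The counterexample is assembled from four copies of the $9$-dimensional algebra of~\cite{aov}, and its irrationality is detected by a Brauer class of the kind introduced by Saltman~\cite{sal}.

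Section~\ref{sect:prelim} sets up a class of objects on which the classical and quantum reductions can be carried out together. The structure theorem is proved in Section~\ref{sect:structure}. Section~\ref{sect:criterion} contains the criterion and its application to $\mathbb Z_2$-contractions, and Section~\ref{sect:counter} contains the counterexample. Some remaining questions are collected in Section~\ref{sect:finish}.

{\sl\underline{Notation}.}
$A_m(C)$ is the $m$-th Weyl algebra over a field $C$, and $\cd_m(C)=\Frac A_m(C)$. A variety $X$ is \emph{stably rational} if $X\times\mathbb A^m$ is rational for some $m$.

\section{Preliminaries on enveloping fields and Lie algebroids}
\label{sect:prelim}

\subsection{The generic orbit}
Let $C_P=\bbk(\q^*)^Q$ be the Poisson centre of $\cp(\q)$ and $C_D$ the centre of $\cd(\q)$. Fix an algebraic closure $\Omega$ of $C_P$. By Rosenlicht's theorem, $\trdeg C_P=\ind\q$, and some dense open subset of $\q^*$ has a geometric quotient with function field $C_P$. The geometric generic fibre $\co$ of this quotient is a coadjoint orbit of $Q_\Omega$. We call it \emph{the generic orbit}. Its function field is $\Omega(\co)=\cp(\q)\otimes_{C_P}\Omega$.

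\begin{lm}\label{lm:exact}
The symplectic form of $\co$ is the differential of a rational $1$-form.
\end{lm}
\begin{proof}
Its pull-back under an orbit map $Q_\Omega\to\co$ is the differential of a left-invariant $1$-form. Restrict this identity to a closed point of the generic fibre of the orbit map. We see that the symplectic form becomes exact over a finite extension of $\Omega(\co)$. Now take the trace, which commutes with $d$, and divide by the degree.
\end{proof}

\subsection{Fields of differential operators}
Let $L/C$ be a finitely generated regular extension of fields of characteristic zero. Write $\cd(L/C)$ for the skew field of fractions of the ring of $C$-linear differential operators on $L$. Write $\cp(L/C)$ for the fraction field of the symmetric algebra of the $L$-space $\Der_C L$, with the usual Poisson bracket. If $L=C(y_1,\dots,y_n)$ is purely transcendental, then $\cd(L/C)=\cd_n(C)$, and we call both $\cd(L/C)$ and $\cp(L/C)$ \emph{Weyl fields}. For algebraic $C'/C$, one has
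\begin{equation}\label{eq:base}
\cd(L/C)\otimes_C C'=\cd(L\otimes_C C'/C'),
\end{equation}
and likewise for $\cp$. Indeed, this holds for the rings of differential operators, and a domain of finite dimension over a skew subfield is a skew field.

A skew field $\Delta$ with centre $C$ is \emph{stably Weyl} if $\Frac(\Delta\otimes_C A_m(C))$ is a Weyl field for some $m$. For Poisson fields, replace $A_m(C)$ by the polynomial ring in $m$ Darboux pairs. Every automorphism of $C$ extends to $\cd_n(C)$, so isomorphisms with Weyl fields may be assumed to be $C$-linear.

\begin{df}
We say that $\q$ \emph{satisfies the weak conjecture} (resp. \emph{satisfies it stably}) if $\cd(\q)\otimes_{C_D}C'$ is a Weyl field (resp. is stably Weyl) for some finite extension $C'/C_D$.
\end{df}

\subsection{Pointed algebroids}

\begin{df}
Let $L$ be a finitely generated extension of $\bbk$. A \emph{pointed algebroid} over $L$ is a finite-dimensional $L$-space $\ah$ with a nonzero vector $1$ and a $\bbk$-bilinear Lie bracket, such that $L=L{\cdot}1$ is an abelian ideal and
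\[
[x,fy]=[x,f]\,y+f[x,y]\qquad (x,y\in\ah,\ f\in L).
\]
\end{df}

Each $x\in\ah$ acts on $L$ by the derivation $\partial_x=[x,\cdot\,]$, and the \emph{anchor} $x\mapsto\partial_x$ is $L$-linear. Its kernel $\es$ is a Lie algebra over $L$ whose centre contains $L$.

Let $\cs(\ah)$ be the symmetric algebra of $\ah$ over $L$, with the vector $1$ identified with the unit. It is a Poisson algebra. Let $\cu(\ah)$ be the $\bbk$-algebra generated by the $\bbk$-space $\ah$, with unit $1$ and relations $f\cdot x=fx$ and $xy-yx=[x,y]$. By Rinehart's Poincar\'e--Birkhoff--Witt theorem~\cite{rin}, we have:
\begin{itemize}
\item[(PBW)] if $1,x_1,\dots,x_r$ is a basis of $\ah$, then the ordered monomials in the $x_i$ form a basis of $\cs(\ah)$, and of $\cu(\ah)$, as a left $L$-space.
\end{itemize}
In particular, both rings are Noetherian domains. Their fields of fractions are denoted by $\cp(\ah)$ and $\cd(\ah)$. The algebroid $\bbk\oplus\q$ over $\bbk$ gives back $\cp(\q)$ and $\cd(\q)$.

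\begin{lm}\label{lm:centraliser}
Suppose that $\es=L$, and put $r=\dim_L\ah-1$. Then $L$ is its own centraliser in $\cp(\ah)$ and in $\cd(\ah)$. Hence both have the centre $\{f\in L\mid[\ah,f]=0\}$. The Poisson bracket of $\cp(\ah)$ has rank $2r$.
\end{lm}
\begin{proof}
The anchor is injective on $\ah/L$. So there are $y_1,\dots,y_r\in L$ and a basis $1,x_1,\dots,x_r$ of $\ah$ with $[x_i,y_j]=\delta_{ij}$. On $\cp(\ah)=L(x_1,\dots,x_r)$ we have $\{\cdot\,,y_j\}=\partial/\partial x_j$. This gives the assertion on the centraliser. The rank is $2r$ because $\{L,L\}=0$ and the derivations $\partial_{x_i}$ are independent.

The degree in the $x_i$ extends to a $\mathbb Z$-filtration of $\cd(\ah)$, whose symbols are the homogeneous elements of $L(x_1,\dots,x_r)$. If $a\ne0$ commutes with all $y_j$, then its symbol is killed by all $\partial/\partial x_j$. Thus $a$ has degree zero and symbol $f\in L$. The element $a-f$ also commutes with the $y_j$. If it were nonzero, it would have negative degree, which we have just excluded.
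\end{proof}

\section{Enveloping fields as fields of differential operators}
\label{sect:structure}

\noindent
Put $n=(\dim\q-\ind\q)/2$.

\begin{thm}\label{thm:structure}
For any algebraic Lie algebra $\q$, there are a field $C$, which is a finite extension of both $C_P$ and $C_D$, and a finitely generated regular extension $L/C$ of transcendence degree $n$, such that
\[
\cp(\q)\otimes_{C_P}C\simeq\cp(L/C)\quad\text{and}\quad
\cd(\q)\otimes_{C_D}C\simeq\cd(L/C).
\]
\end{thm}

By Lemma~\ref{lm:centraliser}, $L$ is a maximal commutative subfield on both sides. Its transcendence degree over $\bbk$ is $n+\ind\q=b(\q)$. Embed $C$ in $\Omega$ over $C_P$ and put $L_\Omega=L\otimes_C\Omega$. The first isomorphism shows that
\begin{equation}\label{eq:orbit}
\Omega(\co)\ \text{ is a purely transcendental extension of }\ L_\Omega .
\end{equation}
Before giving the proof, we note that the weak conjecture is always true up to finite index.

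\begin{cl}
For some finite extension $C'/C_D$, the Weyl field $\cd_n(C')$ contains $\cd(\q)\otimes_{C_D}C'$ and has finite dimension over it.
\end{cl}
\begin{proof}
The orbit $\co$ is unirational, hence so is $L_\Omega$. Thus, for some finite $C'/C$, the field $L'=L\otimes_CC'$ has a finite extension $M$ that is purely transcendental over $C'$. Derivations extend uniquely from $L'$ to $M$, so $\cd(M/C')=M\otimes_{L'}\cd(L'/C')$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:structure}]
Consider the pointed algebroids $\ah$ with $\cp(\ah)\simeq\cp(\q)$ and $\cd(\ah)\simeq\cd(\q)$. Choose one, over a field $L$, for which $\dim_L\ah$ is minimal. By an \emph{ideal} we mean an $L$-subspace of $\es$ that is stable under $\ad\ah$.

\smallskip
{\sf (I)} {\sl No abelian ideal contains $L$ properly.}

Suppose that $1,v_1,\dots,v_s$, with $s\ge1$, is a basis of an abelian ideal. Complete it to a basis of $\ah$ by $x_1,\dots,x_r$. In both $\cs(\ah)$ and $\cu(\ah)$, the ideal generates the polynomial ring $L[v_1,\dots,v_s]$, and $\ah$ acts on this ring by the same derivations. Let $L'$ be its fraction field. Consider
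\[
\ah'=L'\oplus L'x_1\oplus\dots\oplus L'x_r
\]
inside $\cp(\ah)$ and inside $\cd(\ah)$. In either case,
\[
[fx,gy]=f[x,g]\,y-g[y,f]\,x+fg[x,y]\qquad(f,g\in L',\ x,y\in\ah).
\]
So we obtain the same pointed algebroid $\ah'$ over $L'$. By (PBW), the ordered monomials in the $x_j$ are left linearly independent over $L'$. Hence $\cs(\ah')\subset\cp(\ah)$ and $\cu(\ah')\subset\cd(\ah)$. These subrings contain $\ah$, so $\cp(\ah')=\cp(\ah)$ and $\cd(\ah')=\cd(\ah)$. This contradicts minimality.

\smallskip
{\sf (II)} {\sl We have $\es=L\oplus\g$, where $\g=[\es,\es]$ is a semisimple ideal, possibly zero.}

Let $\n$ be the largest nilpotent ideal of the Lie algebra $\es$. For $x\in\ah$, the map $\exp(t\ad x)$ is a semilinear automorphism of $\es\otimes_LL((t))$, so it preserves $\n\otimes_LL((t))$. Taking the coefficient of $t$, we see that $\n$ is stable under $\ad\ah$. The same then holds for its centre and for the terms $\n=\n^1\supset\n^2\supset\cdots$ of its lower central series.

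By (I), the centre of $\n$ is $L$. If $\n^c\ne0=\n^{c+1}$ with $c\ge3$, then $\n^{c-1}$ is abelian and not central, and $L+\n^{c-1}$ contradicts (I). Therefore $\n$ is a Heisenberg algebra. It has a basis $1,p_1,\dots,p_m,q_1,\dots,q_m$ with $[p_i,q_j]=\delta_{ij}$ and $[p_i,p_j]=[q_i,q_j]=0$. We claim that $m=0$.

The subalgebra $N$ generated by $\n$ is $L[p,q]$ in $\cs(\ah)$ and $A_m(L)$ in $\cu(\ah)$. Let $N_2\subset N$ be the space of elements of degree at most $2$. Symmetrisation identifies the two versions of $N_2$. It respects their brackets and the action of $\ah$. Thus the Lie algebra $\ah+N_2$ is the same in $\cs(\ah)$ and in $\cu(\ah)$.

Complete the basis of $\n$ to a basis of $\ah$ by $x_1,\dots,x_r$. Let $\partial_{x_j}$ act on $\n$ by differentiating the coordinates in the chosen basis. Then $\ad x_j-\partial_{x_j}$ is an $L$-linear derivation of $\n$ that kills $1$. Any such derivation has the form $\ad\mu_j$ with $\mu_j\in N_2$. The elements $x'_j=x_j-\mu_j$ commute with all $p_i$ and $q_i$. So do their brackets, which lie in $N_2\oplus\bigoplus_jLx'_j$, and hence in $L\oplus\bigoplus_jLx'_j$. Put $L'=L(q_1,\dots,q_m)$. Then
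\[
\ah'=L'\oplus\bigoplus_iL'p_i\oplus\bigoplus_jL'x'_j
\]
is a pointed algebroid over $L'$, the same inside $\cp(\ah)$ and $\cd(\ah)$. An ordered monomial in the $x'_j$ differs from the corresponding monomial in the $x_j$ by an $N$-linear combination of shorter monomials. By (PBW), the ordered monomials in the $p_i$ and $x'_j$ are therefore independent over $L'$. As in (I), we get $\cp(\ah')=\cp(\ah)$ and $\cd(\ah')=\cd(\ah)$. Since $\dim_{L'}\ah'=\dim_L\ah-m$, minimality gives $m=0$.

If $\mathfrak r$ is the radical of $\es$, then $[\es,\mathfrak r]\subset\n=L$. Hence $\mathfrak r$ is nilpotent, so $\mathfrak r=L$, and (II) follows.

\smallskip
{\sf (III)} {\sl After finite extensions of the centres, $\g$ can be removed.}

We construct a pointed algebroid $\ah_1$ over a field $L_1$, with kernel of the anchor equal to $L_1$, such that $\cp(\ah_1)$ and $\cd(\ah_1)$ are obtained from $\cp(\ah)$ and $\cd(\ah)$ by finite extensions of the centres. The algebra $\g$ need not be split over $L$, and $L$ need not be central, so the construction has to be canonical.

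Let $\cb$ be the $L$-variety of Borel subalgebras of $\g$, and let $\te$ be the abstract Cartan algebra. Put $E=L(\te^*)$ and $L_1=E(\cb)$. Over $L_1$ we have the tautological Borel subalgebra $\be\subset L_1\otimes_L\g$ and its tautological character $\lambda:\be\to L_1$. For $x\in\ah$, the semilinear automorphism $1+\varepsilon\ad x$ of $\g[\varepsilon]$, where $\varepsilon^2=0$, acts on all these objects. This extends $\partial_x$ to $L_1$ and makes $L_1\otimes_L\ah$ a pointed algebroid, in which
\[
[x,\be]\subset\be\quad\text{and}\quad\lambda([x,b])=\partial_x\lambda(b)\qquad(x\in\ah,\ b\in\be).
\]
Explicitly, choose a finite Galois extension $\tilde L/L$ with $\tilde L\otimes_L\g=\tilde L\otimes_\bbk\g_\circ$ for a semisimple $\bbk$-algebra $\g_\circ$. All derivations of $\g_\circ$ are inner, so $\ad x=\partial_x\otimes1+\ad\nu(x)$ with $\nu(x)\in\tilde L\otimes\g_\circ$. On $\tilde L\otimes_LL_1=\tilde L(\cb_\circ\times\te_\circ^*)$, the element $x$ acts as the sum of $\partial_x$, applied to coefficients, and the vector field $\nu(x)$ on $\cb_\circ$. In particular, it kills $\bbk(\te_\circ^*)$.

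The kernel of the anchor of $L_1\otimes_L\ah$ is $L_1\oplus\be$, and $\mathfrak j=\{b-\lambda(b)\mid b\in\be\}$ is an ideal. Set
\[
\ah_1=(L_1\otimes_L\ah)/\mathfrak j,\qquad \es_1=(L_1\otimes_L\es)/\mathfrak j .
\]
The kernel of the anchor of $\ah_1$ is $L_1$, as required.

We first compare $\es$ with $\es_1$. The rings $\cs(\es)$ and $\cu(\es)$ are the symmetric and enveloping algebras of $\g$ over $L$. The field $\cp(\es_1)$ is the function field of the Grothendieck--Springer variety of $\g$, which is birational to $\g^*\times_{\te^*/W}\te^*$, where $W$ is the Weyl group. Thus $\cs(\es)$ embeds in $\cp(\es_1)$ and generates it together with $E$.

The ring $\cu(\es_1)$ consists of the rational sections of the sheaf $\cd_\lambda$ of twisted differential operators on $\cb_E$. The weight $\lambda$ takes transcendental values on all coroots. By the Beilinson--Bernstein theorem~\cite{bb}, which descends to $E$ by flat base change, we have
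\[
\Gamma(\cb_E,\cd_\lambda)=\cu(\es)\otimes_ZE,
\]
where $Z$ is the centre of $\cu(\es)$, and every quasi-coherent $\cd_\lambda$-module is generated by global sections. The Harish-Chandra map $Z\to E$ is injective, so $\cu(\es)$ embeds in $\cu(\es_1)$. For $a\in\cu(\es_1)$, the sheaf of left ideals $\{u\in\cd_\lambda\mid ua\in\cd_\lambda\}$ is nonzero. It therefore has a nonzero global section $u$, and $a=u^{-1}(ua)$. Thus $\cu(\es)$ and $E$ generate the skew field $\cd(\es_1)$.

A basis of $\ah/\es$ is also a basis of $\ah_1/\es_1$. Hence (PBW) gives embeddings $\cp(\ah)\subset\cp(\ah_1)$ and $\cd(\ah)\subset\cd(\ah_1)$. In both cases the larger field is generated by the smaller one and $E$.

It remains to replace $E$ by central elements. The group $\Gamma=\operatorname{Gal}(\tilde L/L)$ acts on $\te_\circ$ by diagram automorphisms, and
\[
E=\tilde L(\te_\circ^*)^\Gamma,\qquad \Frac Z=\tilde L(\te_\circ^*)^{W\rtimes\Gamma},
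\]
with the shifted action of $W$. Put $E_0=\bbk(\te_\circ^*)^\Gamma$. This field is central in $\cd(\ah_1)$. If $w\gamma\in W\rtimes\Gamma$ fixes $E_0$ pointwise, then it acts on $\te_\circ^*$ as a diagram automorphism, so $w=1$. By Galois theory, $E$ is the compositum of $\Frac Z$ and $E_0$. Moreover, $E_0$ is finite over $\bbk(\te_\circ^*)^{W\rtimes\Gamma}\subset C_D$. Thus $\cd(\ah_1)$ is generated by $\cd(\ah)$ and the central subfield $C_DE_0$, which is finite over $C_D$.

The ring $\cd(\ah)\otimes_{C_D}C_DE_0$ is simple, so it embeds in $\cd(\ah_1)$. Being a domain of finite dimension over $\cd(\ah)$, it is a skew field. Hence it equals $\cd(\ah_1)$, and $C_DE_0$ is the centre of $\cd(\ah_1)$. The same argument with the linear action of $W$ gives $\cp(\ah_1)=\cp(\ah)\otimes_{C_P}C_PE_0$, with Poisson centre $C_PE_0$. Here the tensor product is a field because $C_P$ is algebraically closed in $\cp(\ah)$.

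By Lemma~\ref{lm:centraliser}, the two centres are the same subfield $C$ of $L_1$. As the field of constants of a family of derivations, $C$ is algebraically closed in $L_1$. So $L_1/C$ is regular.

\smallskip
{\sf (IV)} {\sl The algebroid $\ah_1$ is isomorphic to $L_1\oplus\Der_CL_1$.}

The Poisson bracket of $\cp(\q)$ has rank $2n$, so $\dim_{L_1}\ah_1/L_1=n$ by Lemma~\ref{lm:centraliser}. It follows that $\trdeg_\bbk L_1=\dim\q-n$. Since $\trdeg_\bbk C=\ind\q$, we get $\trdeg_CL_1=n$. Thus the anchor maps $\ah_1$ onto $\Der_CL_1$.

Take a transcendence basis $y_1,\dots,y_n$ of $L_1/C$ and elements $x_i\in\ah_1$ with $\partial_{x_i}=\partial/\partial y_i$. Then $\omega_{ij}=[x_i,x_j]$ lies in $L_1$. Put $\omega=\sum_{i<j}\omega_{ij}\,dy_i\wedge dy_j$. Up to signs, the symplectic form of $\cp(\ah_1)=L_1(x_1,\dots,x_n)$ over $C$ is $\sum dx_i\wedge dy_i+\omega$. By Lemma~\ref{lm:exact}, it is exact after extending scalars to $\Omega$, hence already over $C$. So $\omega$ has a primitive over $L_1(x_1,\dots,x_n)$. Substituting general constants for the $x_i$, we obtain $\omega=d(\sum h_i\,dy_i)$ with $h_i\in L_1$. The elements $x_i-h_i$ commute. This proves (IV), and the theorem holds with $L_1$ in the role of $L$.
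\end{proof}

\section{Stably Weyl fields and stably rational orbits}
\label{sect:criterion}

\begin{thm}\label{thm:criterion}
For an algebraic Lie algebra $\q$, the following conditions are equivalent:
\begin{itemize}
\item[\sf (i)] $\q$ satisfies the weak Gelfand--Kirillov conjecture stably;
\item[\sf (ii)] the Poisson field $\cp(\q)\otimes_{C_P}C'$ is stably Weyl for some finite extension $C'/C_P$;
\item[\sf (iii)] the generic orbit $\co$ is stably rational over $\Omega$.
\end{itemize}
\end{thm}

The difficult implication is (i)$\Rightarrow$(iii), because an isomorphism of skew fields need not respect any filtration. It rests on the following statement.

\begin{prop}\label{prop:modp}
Let $\Omega$ be an algebraically closed field of characteristic zero, and let $M/\Omega$ be finitely generated of transcendence degree $n$. If $\cd(M/\Omega)$ is a Weyl field, then $M(t_1,\dots,t_n)$ is purely transcendental over $\Omega$.
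\end{prop}
\begin{proof}
Choose a smooth affine model $Y$ of $M$ with \'etale coordinates, and let $\partial_1,\dots,\partial_n$ be the corresponding vector fields. Let $z_1,\dots,z_l$ be a list of generators of $\Omega[Y]$ followed by the $\partial_i$. Their symbols embed $X=T^*Y\simeq Y\times\mathbb A^n$ in $\mathbb A^l$. We must show that $X$ is rational.

Identify $\cd(M/\Omega)$ with $\cd_N(\Omega)$, and let $w_1,\dots,w_{2N}$ be the standard generators of $A_N(\Omega)$. Write
\[
z_i=a_i^{-1}b_i,\qquad w_j=c_j^{-1}e_j,\qquad c_j=f_j^{-1}g_j,
\]
where $a_i,b_i,f_j,g_j\in A_N(\Omega)$ and $c_j,e_j$ are differential operators on $Y$. Let $d$ bound the degrees of all $a_i$ and $b_i$. Choose a finitely generated subring $R\subset\Omega$, smooth over $\mathbb Z$, with the following properties:
\begin{itemize}
\item $Y$ has a model $Y_R$ that is \'etale over $\mathbb A^n_R$ and has geometrically integral fibres, and the chosen generators of $\Omega[Y]$ generate $R[Y_R]$;
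\item $a_i,b_i,f_j,g_j\in A_N(R)$, and $c_j,e_j$ lie in $\Lambda=R[Y_R]\langle\partial_1,\dots,\partial_n\rangle$;
\item each of $a_i,f_j,g_j$ has a coefficient that is invertible in $R$.
\end{itemize}
Then $\Lambda\subset\cd_N(\Frac R)$.

\smallskip
{\sf (I)} {\sl Reduction modulo $p$.}
Let $p$ be a large prime and $\mathfrak p$ a minimal prime over $pR$. Then $R_{\mathfrak p}$ is a discrete valuation ring; call its residue field $\kappa$. Since $A_N(\kappa)$ is an Ore domain, the minimum of the valuations of the coefficients defines a valuation of $A_N(\Frac R)$. It extends to $\cd_N(\Frac R)$, with residue skew field $\cd_N(\kappa)$. The $a_i,f_j,g_j$ are units for this valuation. So the $z_i$ are integral and the $c_j$ are units. We obtain a homomorphism
\[
\varphi:\Lambda_\kappa=\Lambda\otimes_R\kappa\longrightarrow\cd_N(\kappa).
\]
Its image generates the skew field $\cd_N(\kappa)$, because $w_j=\varphi(c_j)^{-1}\varphi(e_j)$.

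The ring $\Lambda_\kappa$ is that of crystalline differential operators on $Y_\kappa$. By~\cite[Sections 1--2]{bmr}, it is an Azumaya algebra of rank $p^{2n}$ over its centre $Z=\kappa[z_1^p,\dots,z_l^p]$. In the coordinates $z_i^p$, the variety $X'=\Spec Z$ is the base change of $X_R\subset\mathbb A^l_R$ along the homomorphism $R\to\kappa$, $r\mapsto\bar r^{\,p}$.

The subring $\varphi(Z)$ is central in $\cd_N(\kappa)$. Let $F$ be its fraction field. The central simple $F$-algebra $\Lambda_\kappa\otimes_ZF$ embeds in $\cd_N(\kappa)$. It is therefore a skew field, and so it equals $\cd_N(\kappa)$. Comparing centres and degrees, we get $N=n$ and $F=\kappa(w_1^p,\dots,w_{2n}^p)$. As $Z$ is a domain of dimension $2n$, the map $\varphi$ is injective on $Z$. Thus the elements $\zeta_i=\varphi(z_i)^p\in F$ define a birational map $\mathbb A^{2n}_\kappa\dashrightarrow X'$.

\smallskip
{\sf (II)} {\sl A degree bound independent of $p$.}
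Let $\mathsf N:\cd_n(\kappa)\to F$ be the determinant of left multiplication. The monomials $w^\alpha$ with $0\le\alpha_j<p$ form a basis of $A_n(\kappa)$ over $\kappa[w_1^p,\dots,w_{2n}^p]$. If $a\in A_n(\kappa)$ has degree at most $d$, then $aw^\alpha=\sum_\beta m_{\alpha\beta}w^\beta$, where $m_{\alpha\beta}$ has degree at most $d+|\alpha|-|\beta|$ in the $w_j$. Hence $\mathsf N(a)$ has degree at most $dp^{2n}$ in the $w_j$, that is, at most $dp^{2n-1}$ in the $w_j^p$. Now
\[
\zeta_i^{\,p^{2n}}=\mathsf N(\zeta_i)=\bigl(\mathsf N(\bar b_i)/\mathsf N(\bar a_i)\bigr)^p .
\]
It follows that the numerator and the denominator of $\zeta_i$, in lowest terms, have degree at most $d$ in the variables $w_j^p$.

\smallskip
{\sf (III)} {\sl Return to characteristic zero.}
The $l$-tuples of fractions in $2n$ variables, with numerators and denominators of degree at most $d$, are parametrised by a scheme of finite type over $R$. The tuples that define a birational map onto the corresponding fibre of $X_R$ form a constructible subset. By Chevalley's theorem, its image in $\Spec R$ is constructible. The homomorphism $r\mapsto\bar r^{\,p}$ has kernel $\mathfrak p$, so (I) and (II) show that this image contains infinitely many primes of height one. It is therefore dense and contains the generic point. Hence $X$ is rational over $\Omega$.
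\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:criterion}]
Let $L/C$ be as in Theorem~\ref{thm:structure}. For algebraic $C'/C$, put
\[
L_{C',m}=(L\otimes_CC')(s_1,\dots,s_m).
\]
By~\eqref{eq:base}, extending the centre to $C'$ and adding $m$ pairs of Weyl variables turns $\cd(\q)$ into $\cd(L_{C',m}/C')$, and $\cp(\q)$ into $\cp(L_{C',m}/C')$.

By~\eqref{eq:orbit}, condition (iii) means that $L_{\Omega,m}$ is purely transcendental over $\Omega$ for some $m$. In that case $L_{C',m}$ is purely transcendental over some finite extension $C'$ of $C$, and (i) and (ii) follow. The implication (ii)$\Rightarrow$(iii) is obtained by forgetting the bracket. If (i) holds, then $\cd(L_{\Omega,m}/\Omega)$ is a Weyl field for some $m$, and Proposition~\ref{prop:modp} gives (iii).
\end{proof}

Recall that the $\mathbb Z_2$-contraction attached to an involution $\sigma$ of a semisimple Lie algebra $\g=\g_0\oplus\g_1$ is $\ka=\g_0\ltimes\g_1$, with $\g_1$ made abelian.

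\begin{cl}\label{cl:positive}
The weak conjecture holds stably in each of the following cases:
\begin{itemize}
\item[\sf (i)] the stabiliser in $Q_\Omega$ of a point of $\co$ is connected;
\item[\sf (ii)] $\q$ is a $\mathbb Z_2$-contraction of a semisimple Lie algebra.
\end{itemize}
\end{cl}
\begin{proof}
We work over $\Omega$. If $H$ is a connected solvable subgroup of a connected affine group $G$, then $G\to G/H$ has a rational section. Since $G$ and $H$ are rational varieties, $G/H$ is stably rational. This proves (i), because the stabiliser in $\q$ of a regular linear form is abelian~\cite[1.11.7]{dix}.

For (ii), we use the standard facts on symmetric pairs recalled in~\cite[Sections 2--3]{py}. Let $G$ be the adjoint group of $\g$ and $G_0$ the connected subgroup with Lie algebra $\g_0$. Let $\ce\subset\g_1$ be a Cartan subspace, and $\te=\te_0\oplus\ce$ a $\sigma$-stable Cartan subalgebra, with torus $T$. Put $T_0=T\cap G_0$. A general coadjoint orbit of $G_0\ltimes\g_1$ passes through a general point of $\te_0\oplus\ce$, and the stabiliser of this point is $T_0\ltimes\ce$. Thus $\co$ is a vector bundle over $G_0/T_0$.

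Choose a parabolic subgroup with Levi factor $Z_G(\ce)$ that is sent to its opposite by $\sigma$. Let $U$ be its unipotent radical. Then $TU\cap\sigma(TU)=T$, so $G_0\cap TU=T_0$. The centraliser of $\ce$ in $\g$ lies in $\g_0+\ce$, so $\g_0+\te+\operatorname{Lie}U=\g$. Hence $G_0/T_0$ is open in $G/TU$, which is stably rational.
\end{proof}

\section{A semi-direct product with irrational generic orbits}
\label{sect:counter}

\noindent
By Corollary~\ref{cl:positive}, a counterexample must have a disconnected generic stabiliser. We start with a representation whose generic stabiliser is finite.

Equip $\bbk^3$ with the standard quadratic form. Let $V=(\bbk^3\oplus\bbk^3)^4$, with elements $(u_i,v_i)_{1\le i\le4}$. The group $G'=(SO_3\times\mathbb G_a)^4$ acts on $V$ by
\[
(u_i,v_i)\mapsto\bigl(g_iu_i,\ g_i(v_i+s_iu_i)\bigr).
\]
Let the torus $T=\mathbb G_m^4$ act by $(u_i,v_i)\mapsto(\alpha_iu_i,\ \alpha_i^{-1}\delta_iv_i)$, with the following characters:
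\[
\begin{array}{c|cccc}
i&1&2&3&4\\ \hline
\alpha_i&t_3&t_1&t_2&(t_1t_2)^{-1}\\
\delta_i&t_4&t_4^{-1}&t_3^{-1}&(t_3t_4)^{-1}
\end{array}
\]
This torus normalises $G'$. Put $G=T\ltimes G'$, a connected group of dimension $20$, and $\g=\operatorname{Lie}G$. Our Lie algebra is
\[
\q=\g\ltimes V^*,\qquad\dim\q=44,
\]
where $V^*$ is an abelian ideal.

\begin{thm}\label{thm:counter}
The algebraic Lie algebra $\q$ has the following properties.
\begin{itemize}
\item[\sf (i)] The Poisson centre of $\cs(\q)$ is a polynomial ring in $\ind\q=4$ variables. The ideal $V^*$ is a commutative polarisation, that is, $\dim V^*=b(\q)$.
\item[\sf (ii)] The generic orbit is not stably rational.
\item[\sf (iii)] Neither $\cd(\q)$ nor $\cp(\q)$ becomes stably Weyl after a finite extension of its centre. In particular, the weak Gelfand--Kirillov conjecture is false.
\end{itemize}
\end{thm}

By (i), $\cs(V^*)$ is a polynomial maximal commutative subalgebra of transcendence degree $b(\q)$, and it lifts to $\cu(\q)$. In these respects $\q$ is as well behaved as the $\mathbb Z_2$-contractions of maximal rank in~\cite[Section 3]{py}.

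We shall use some standard facts on Brauer groups of fields containing $\Omega$, see~\cite{gs,sal}. The class of a quaternion algebra is denoted by $(a,b)$. It is bimultiplicative and depends only on $a$ and $b$ modulo squares. Note that all elements of $\Omega$, including $-1$, are squares.

$(\dagger_1)$ Consider a discrete valuation, trivial on $\Omega$, with uniformiser $\pi$ and residue field $\kappa$. For units $u,u'$, the residue of $(\pi^eu,\pi^{e'}u')$ is the class of $\bar u'^{\,e}\,\bar u^{\,e'}$ in $\kappa^\times/\kappa^{\times2}$.

$(\dagger_2)$ If $M$ is the function field of a stably rational variety over $\Omega$, then a $2$-torsion class in $\Br(M)$ with trivial residues at all such valuations is zero.

$(\dagger_3)$ The kernel of the map from $\Br(F)$ to the Brauer group of the function field of the conic of $(a,b)$ is generated by $(a,b)$.

$(\dagger_4)$ If $X$ is a smooth integral $F$-variety with an $F$-point, then $\Br(F)\to\Br(F(X))$ is injective.

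\begin{proof}[Proof of Theorem~\ref{thm:counter}]
{\sf (I)} {\sl Orbits and invariants.}
Put
\[
a_i=\langle u_i,u_i\rangle,\qquad d_i=\langle u_i,u_i\rangle\langle v_i,v_i\rangle-\langle u_i,v_i\rangle^2 .
\]
These functions are $G'$-invariant and have $T$-weights $\alpha_i^2$ and $\delta_i^2$. Let $V^\circ\subset V$ be the open set where none of them vanishes. On $V^\circ$, there is a unique $s_i$ that makes $v_i+s_iu_i$ orthogonal to $u_i$. The group $SO_3$ acts simply transitively on the orthogonal pairs with prescribed nonzero squares. Thus $(a,d):V^\circ\to\mathbb G_m^8$ is a $G'$-torsor. The $T$-orbits in $\mathbb G_m^8$ are the level sets of
\[
z_1=d_1d_2,\qquad z_2=a_1d_3,\qquad z_3=a_2a_3a_4,\qquad z_4=a_1d_1d_4 .
\]
So the $G$-orbits in $V^\circ$ are the level sets of $z_1,\dots,z_4$. They have dimension $20=\dim G$.

For $v\in V^\circ$ we have $\g_v=0$, so the subgroup $V^*$ acts transitively on $\g^*\times\{v\}\subset\q^*$. The coadjoint orbit through this set is therefore $\g^*\times Gv$. Hence $\ind\q=4$ and $b(\q)=24=\dim V^*$. It also follows that $\cs(\q)^\q=\bbk[V]^G$. The map $(a,d):V\to\mathbb A^8$ is onto, so $\bbk[V]^{G'}=\bbk[a_1,d_1,\dots,a_4,d_4]$. A $T$-invariant monomial in these variables is determined by the exponents of $d_2,d_3,a_4,d_4$, and so is a monomial in the $z_j$. Thus $\bbk[V]^G=\bbk[z_1,\dots,z_4]$, and (i) is proved.

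The generic orbit is $\g^*_\Omega\times Y$, where $Y\subset V_\Omega$ is given by $z_j=c_j$ for certain $c_j\in\Omega^\times$. It remains to show that $Y$ is not stably rational.

\smallskip
{\sf (II)} {\sl Four quaternion algebras.}
Put $x_1=a_2$, $x_2=a_3$, $x_3=a_1$, $x_4=d_1$, and
\[
F=\Omega(x_1,x_2,x_3,x_4)\subset M=\Omega(Y).
\]
The $x_i$ are algebraically independent. On $Y$ we have, modulo squares in $F$,
\[
d_2\equiv x_4,\qquad d_3\equiv x_3,\qquad a_4\equiv x_1x_2,\qquad d_4\equiv x_3x_4 .
\]
So the classes $(a_i,d_i)\in\Br(F)$ are
\begin{equation}\label{eq:symbols}
(x_3,x_4),\qquad(x_1,x_4),\qquad(x_2,x_3),\qquad(x_1x_2,x_3x_4).
\end{equation}
Let $X$ be the generic fibre of $(x_1,\dots,x_4):Y\to\mathbb G_m^4$. It is a $G'$-torsor over $F$, hence smooth and geometrically integral, and $F(X)=M$.

The variety $X$ has a point over an extension $F'$ of $F$ if and only if all classes~\eqref{eq:symbols} vanish over $F'$. Indeed, a pair $(u,v)$ with invariants $a,d$ exists if and only if the form $\langle1,1,1\rangle$ contains $\langle a,d/a\rangle$. By comparing discriminants, this means that $\langle1,1,1\rangle\simeq\langle a,d,ad\rangle$. As $-1$ is a square, these are the norm forms on the pure quaternions of the split algebra and of $(a,d)$. They are isometric exactly when $(a,d)=0$.

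In particular, the classes~\eqref{eq:symbols} vanish over $M$. Expanding the last one, we find that
\[
\beta:=(x_1,x_3)=(x_2,x_4)\quad\text{in }\Br(M).
\]

{\sf (III)} {\sl The class $\beta$ is nonzero.}
Taking residues along the divisors $x_i=0$ shows that the six classes $(x_i,x_j)$, $i<j$, are linearly independent over $\mathbb F_2$ in $\Br(F)$. The span of~\eqref{eq:symbols} has the basis
\[
(x_3,x_4),\quad(x_1,x_4),\quad(x_2,x_3),\quad(x_1,x_3)+(x_2,x_4),
\]
so it does not contain $(x_1,x_3)$. Let $F'$ be the function field of the product of the four conics attached to~\eqref{eq:symbols}. Applying $(\dagger_3)$ four times, we see that $(x_1,x_3)$ is nonzero over $F'$. By (II), $X$ has an $F'$-point. By $(\dagger_4)$, the class stays nonzero over $F'(X)$. This field contains $M$, so $\beta\ne0$.

\smallskip
{\sf (IV)} {\sl All residues of $\beta$ vanish.}
Take a discrete valuation of $M$, trivial on $\Omega$, with uniformiser $\pi$ and residue field $\kappa$. Write $x_i$ as $\pi^{e_i}$ times a unit, and let $w_i$ be the class of this unit in $\kappa^\times/\kappa^{\times2}$. We write this group additively and read the $e_i$ modulo $2$. By $(\dagger_1)$, the residue of $(x_i,x_j)$ is $r_{ij}=e_iw_j+e_jw_i$. Therefore
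\begin{equation}\label{eq:triple}
e_ir_{jk}+e_jr_{ik}+e_kr_{ij}=0\qquad(i<j<k).
\end{equation}
By (II), we have $r_{34}=r_{14}=r_{23}=0$, and the residue of $\beta$ is $r=r_{13}=r_{24}$.

Suppose that $r\ne0$. For the triples $(1,3,4)$ and $(2,3,4)$, Eq.~\eqref{eq:triple} reads $e_4r=0$ and $e_3r=0$. So $e_3=e_4=0$. Then $r=e_1w_3=e_2w_4$, whence $e_1=e_2=1$ and $r=w_3$. But now $r_{23}=w_3=r\ne0$, a contradiction.

\smallskip
By (III), (IV) and $(\dagger_2)$, the variety $Y$ is not stably rational. This proves (ii), and (iii) follows from Theorem~\ref{thm:criterion}.
\end{proof}

\section{Concluding remarks and open problems}
\label{sect:finish}

\noindent
After a finite extension of the centre, every algebraic Lie algebra has a maximal commutative subfield $L$, of transcendence degree $b(\q)$, which is shared by the classical and quantum fields and from which both can be recovered. What can fail is the rationality of $L$ over the centre. By~\eqref{eq:orbit}, the stable birational class of $L_\Omega$ is that of the generic orbit, so another choice of $L$ does not help.

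At the level of rings, Problem~(2) of~\cite[Section 5]{py} asks whether, for a $\mathbb Z_2$-contraction $\ka$ with the codim--$3$ property, every maximal commutative subalgebra of $\cs(\ka)$ of transcendence degree $b(\ka)$ is polynomial. The answer is negative.

\begin{ex}\label{ex:nonpol}
The algebra $\ka=\mathfrak{sl}_3\ltimes\mathfrak{sl}_3$ has the codim--$3$ property by~\cite[Section 4]{py}, and $b(\ka)=10$. Write points of $\ka^*$ as pairs $(\alpha,\beta)$ of traceless matrices, so that the abelian ideal consists of the linear functions of $\beta$. Let $\te\subset\mathfrak{sl}_3$ be the diagonal subalgebra of the first factor, with torus $T$. Let $\mathcal R$ be generated by the entries of $\beta$, by $\te$, and by the central elements $\tr(\alpha\beta)$ and $\tr(\alpha\beta^2)$.

The differentials of these twelve generators are independent whenever $\beta$ is regular and commutes with no nonzero element of $\te$. This holds outside a set of codimension at least $2$. By~\cite[Theorem 1.1]{ppy}, homogeneous polynomials with this property generate an algebraically closed subalgebra. Since $T$ is connected,
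\[
\mathcal R^T=\bbk[\mathfrak{sl}_3]^T\otimes\cs(\te)\otimes\bbk[\tr(\alpha\beta),\tr(\alpha\beta^2)]
\]
is also algebraically closed in $\cs(\ka)$. It is Poisson-commutative of transcendence degree $10$, and hence maximal. But $\bbk[\mathfrak{sl}_3]^T$ is the ring of a singular hypersurface, with the relation
\[
(\beta_{12}\beta_{23}\beta_{31})(\beta_{21}\beta_{32}\beta_{13})=(\beta_{12}\beta_{21})(\beta_{23}\beta_{32})(\beta_{13}\beta_{31}).
\]
So $\mathcal R^T$ is not polynomial.
\end{ex}

Theorem~\ref{thm:criterion} characterises only the stable form of the weak conjecture. Our methods also do not decide the original conjecture in types $\mathbf C$ and $\mathbf G_2$.

\begin{qtn}
(1) If $\q$ satisfies the weak conjecture stably, does it satisfy it without extra Weyl variables?

(2) Suppose that $\cs(\q)^\q$ is a polynomial ring in $\ind\q$ variables and that the non-regular points of $\q^*$ have codimension at least $2$. Is the generic orbit stably rational?

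(3) Which finite groups occur as component groups of generic coadjoint stabilisers?
\end{qtn}

\end{document}
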